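\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hT}{\widehat{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\newcommand{\SL}{\mathrm{SL}}
\def\bq{\begin{quotation}}
\def\eq{\end{quotation}}

\begin{document}

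\title{Stationary Measures on Homogeneous Spaces\\ of Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group, $\mu$ a Zariski dense probability measure on $G$
with compact support, and $H$ any non-discrete closed subgroup.
We prove that $G/H$ carries a $\mu$-stationary probability measure exactly when
$H$ has finite covolume in a parabolic subgroup of $G$, and we describe all these
measures. In particular, for all $k<d$, the random walk on the space of
$k$-lattices of $\R^d$ equidistributes towards a unique stationary measure.
\end{abstract}

{\footnotesize\tableofcontents}
\newpage

%1
\section{Introduction}

\subsection{Random Walks on Homogeneous Spaces}
{\let\thefootnote\relax\footnotetext{Key words: homogeneous space, parabolic
subgroup, random walk, recurrence, stationary probability.
AMS-MSC: 22E40, 37A17, 60B15.}}

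Let $G$ be a connected non-compact linear Lie group with simple Lie algebra.
Let $\mu$ be a probability measure on $G$ whose support is compact and generates
a Zariski dense subgroup; it may be finite. Given a closed subgroup $H$, we follow
the trajectories $g_n\cdots g_1x$ in $X=G/H$, where the $g_j$ are independent
with law $\mu$.

\begin{df}
A measure $\nu$ on $X$ is \emph{stationary} if $\mu*\nu=\nu$.
The walk is \emph{uniformly recurrent in law} if for every $\eps>0$ some compact
set $D$ satisfies $\liminf_n\mu^{*n}*\delta_x(D)\geq 1-\eps$ for all $x\in X$.
It \emph{equidistributes towards} $\nu$ if, for all $x\in X$, one has the weak
convergences
\[\textstyle
\frac1n\sum_{j=1}^n\mu^{*j}*\delta_x\longrightarrow\nu
\quad\text{and, almost surely,}\quad
\frac1n\sum_{j=1}^n\delta_{g_j\cdots g_1x}\longrightarrow\nu .\]
\end{df}

Which spaces $G/H$ carry a stationary probability measure, and what are these
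measures? The answer is known for two classes of subgroups. When $H$ is algebraic,
Benoist and Quint \cite{BQ4} proved that $G/H$ has to be compact, and the measures
are described in \cite{GR} and \cite{BQ4}. When $H$ is a lattice, they proved in
\cite{BQ1} that an ergodic stationary measure is either finitely supported or the
Haar measure; Eskin and Lindenstrauss \cite{EL} later dealt with all discrete
subgroups.

Subgroups which are neither algebraic nor discrete were first considered by Sargent
and Shapira \cite{SS}, who solved the problem for the space of $2$-lattices
of $\R^3$. As further cases to be treated, they single out the space of $k$-lattices
of $\R^d$ and more general bundles whose fibers are lattice quotients. Gorodnik, Li
and Sert \cite{GLS} studied such bundles when $\mu$ is Zariski dense in a copy of
$\SL(2,\R)$ or $\mathrm{PGL}(2,\R)$, and pointed to general acting groups as a
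remaining challenge.

We answer the question for every non-discrete closed subgroup $H$. The guiding idea
comes from the work of Benoist and Bru\`ere \cite{BB} on affine Grassmannians:
in a non-split extension whose submodule grows faster than its quotient, the walk
is driven towards the submodule. We apply this idea to the tangent bundle of a
suitable quotient of $G/H$.

\subsection{Action on the Space of $k$-Lattices}

Take $G=\SL(d,\R)$ and $1\leq k<d$. Let $\mathcal L_{k,d}$ be the space of discrete
subgroups of rank $k$ of $\R^d$, up to homothety. Let $\mathcal L^+_{k,d}$ be the
space of triples formed by a $k$-plane $V$, a lattice of $V$ and a lattice of
$\R^d/V$, each lattice being taken up to homothety. Both spaces fiber over the
Grassmannian of $k$-planes, which has a unique stationary probability measure,
the \emph{Furstenberg measure}. Each fiber has a Haar probability measure.

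\begin{thm}\label{thmlat}
Let $X$ be $\mathcal L_{k,d}$ or $\mathcal L^+_{k,d}$.\\
a) There is exactly one stationary probability measure $\nu$ on $X$. It is the
integral of the Haar measures of the fibers against the Furstenberg measure.\\
b) The walk on $X$ is uniformly recurrent in law and equidistributes towards $\nu$.
\end{thm}

For $\mathcal L_{2,3}$ this is the theorem of Sargent and Shapira. The \emph{shape}
of a lattice in a Euclidean space is its class modulo similarities.

\begin{cor}\label{corjoint}
Let $\Delta$ be a primitive subgroup of rank $k$ of $\Z^d$ and $h_n=g_n\cdots g_1$.
Almost surely, the span of $h_n\Delta$, the shape of $h_n\Delta$ and the shape of
$h_n\Z^d/h_n\Delta$ equidistribute jointly towards the product of the Furstenberg
measure and of the two Haar measures.
\end{cor}

\begin{proof}
The map from $\mathcal L^+_{k,d}$ to pairs of shapes sends the Haar measure of every
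fiber to the product of the two Haar measures.
\end{proof}

\begin{cor}
Let $\Gamma$ be a Zariski dense subgroup of $\SL(d,\R)$ and $\Delta$ a discrete
subgroup of $\R^d$ of rank $k<d$. The shapes of the $\gamma\Delta$,
$\gamma\in\Gamma$, are dense in the space of shapes.
\end{cor}

\begin{proof}
Some finite subset of $\Gamma$ generates a Zariski dense subgroup. Apply
Theorem \ref{thmlat} to the uniform measure on this subset.
\end{proof}

\subsection{Action on $G/H$}

We return to a general group $G$. We say that $H$ has \emph{finite covolume} in a
closed subgroup $Q\supset H$ if $Q/H$ carries a $Q$-invariant probability measure.
Suppose that this holds for a parabolic subgroup $Q$, with identity component $Q^0$.
Then $X_0:=G/Q^0H$ is a finite cover of the flag variety $G/Q$. Let $m_0$ be the
invariant probability measure on $Q^0H/H$.

\begin{df}
The \emph{natural lift} to $G/H$ of a probability measure $\nu_0$ on $X_0$ is the
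measure $\int_{X_0}g_*m_0\;d\nu_0(gQ^0H)$.
\end{df}

\begin{thm}\label{thmmain}
Let $H\neq G$ be a non-discrete closed subgroup of $G$ and $X=G/H$.\\
a) If $H$ does not have finite covolume in any parabolic subgroup of $G$, then $X$
carries no stationary probability measure, and
$\frac1n\sum_{j=1}^n\mu^{*j}*\delta_x$ converges weakly to $0$ for every $x\in X$.\\
b) If $H$ has finite covolume in a parabolic subgroup $Q$, then the walk is uniformly
recurrent in law, and the stationary probability measures on $X$ are exactly the
natural lifts of those on $X_0$. The number of ergodic ones is at least one and at
most the number of connected components of $Q/H$.\\
c) If moreover $Q/H$ is connected, the walk equidistributes towards the unique
stationary probability measure.
\end{thm}

Note that the criterion does not depend on $\mu$. The Zariski density of $\mu$ in $G$
cannot be dropped: Sargent and Shapira found other stationary measures on
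$\mathcal L_{2,3}$ for walks in $\mathrm{SO}(2,1)$. We say nothing about walks in
proper algebraic subgroups of $G$.

\subsection{Strategy of the Proof}

Chapter \ref{chalg} derives Theorem \ref{thmlat} from Theorem \ref{thmmain}. It then
places $H$ inside a parabolic subgroup $Q$, so that $X$ fibers over $G/Q$.

Chapter \ref{chrec} establishes uniform recurrence (Proposition \ref{proprec}). As in
\cite{EM} and \cite{BB}, we raise a proper function to a small power so that the walk
contracts it. Our function is an inverse injectivity radius in the fibers, a choice
inspired by \cite{GLM}.

Chapter \ref{chatom} shows that the limit measures have no atoms
(Proposition \ref{propatom}). The tangent bundle is an extension of the horizontal
directions, which contract, by the vertical ones, which expand. After the base has
been made as small as possible, no horizontal direction splits off
(Lemma \ref{lemsplit}). This is the counterpart of hypothesis $(H3)$ of \cite{BB},
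and it forces every tangent vector to grow. Hence the joining measure does not charge
the diagonal. Atoms are also excluded through expansion near the diagonal in
\cite{BQ1} and \cite{SS}. Our version uses an additive drift function, in the spirit
of \cite{BdS} and \cite{AEV}, and does not require the fibers to have finite volume.

Chapter \ref{chdrift} proves that the limit measures are invariant under a simple
factor of $Q$ (Proposition \ref{propsimple}). The method is the exponential drift of
Benoist and Quint \cite{BQ1}, \cite{BQ2}, which was adapted to a bundle in \cite{SS}.
We give the whole argument in our setting.

Chapter \ref{chend} concludes by induction on the number of simple factors.
Appendix \ref{app} states the known results that we use.

\medskip
Passing to a finite cover, we assume that $G$ is the group of real points of an
algebraic group. Lie algebras are denoted by gothic letters. We fix $c_0$ such that
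$\|\Ad g^{\pm1}\|\leq e^{c_0}$ on the support of $\mu$.

%2
\section{Subgroups of Parabolic Subgroups}\label{chalg}
\bq
This chapter contains the group theory needed for Theorem \ref{thmmain}.
\eq

\subsection{The Spaces of $k$-Lattices}

\begin{proof}[Proof of Theorem \ref{thmmain} $\Longrightarrow$ Theorem \ref{thmlat}]
The group $\SL(d,\R)$ is transitive on $X$. Let $Q$ be the stabilizer of $\R^k$ and
$H\subset Q$ the stabilizer of a point above $\R^k$. The group $H$ contains the
unipotent radical of $Q$, so it is not discrete. The fiber $Q/H$ is the space of
lattices of $\R^k$ up to homothety, or its product with the same space for
$\R^d/\R^k$. It is connected and its Haar probability measure is $Q$-invariant.
Parts b) and c) of Theorem \ref{thmmain} apply with $X_0=G/Q$.
\end{proof}

\subsection{Full Subgroups}
\bq
We attach to $H$ a parabolic subgroup $Q$ and a discrete subgroup $\Lambda$ of a
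semisimple quotient of $Q$.
\eq

Fix an Iwasawa decomposition $G=KAN$, with Cartan involution $\vartheta$ and the
associated $K$-invariant Euclidean norm on $\g g$. Let $P=MAN$ be the minimal
parabolic subgroup and $\Pi$ the set of simple restricted roots. A subset
$\Theta\subset\Pi$ defines a parabolic subgroup $Q=Q_\Theta=L\ltimes N_Q$ containing
$P$. We have
\[\textstyle \g l=\g s\oplus\g z,\qquad \g s=\bigoplus_{i\in I}\g s_i ,\]
where the $\g s_i$ are the non-compact simple ideals of $\g l$, indexed by the
connected components $\Theta_i$ of $\Theta$, and $\g z$ is their centralizer in
$\g l$. Let $S$ and $S_i$ be the corresponding connected subgroups and $A_Q$ the
subgroup of $A$ on which the roots of $\Theta$ vanish. Then $L=SMA_Q$, the group $L/S$
is the product of $A_Q$ by a compact group, $L$ normalizes each $\g s_i$, and $L$ acts
isometrically on $\g z$. We let $Q$ act on $\g l$ through $L=Q/N_Q$.

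\begin{df}
A closed subgroup $H\subset Q$ is \emph{full in $Q$} if its Zariski closure contains
$SA_QN_Q$.
\end{df}

\begin{lem}\label{lemfull}
a) If $G/H$ carries a stationary probability measure, a conjugate of $H$ is full in
some $Q_\Theta$.\\
b) If $H$ has finite covolume in $Q$, then $H$ is full in $Q$.\\
c) If $H$ is full in $Q$, and if $H\neq G$ is not discrete, then $Q\neq G$.
\end{lem}

\begin{proof}
a) Let $H'$ be the Zariski closure of $H$. The space $G/H'$ carries a stationary
probability measure, so by Fact \ref{factalg} we may assume that $H'\supset AN$.
The rest is classical (compare \cite{Wit}). The algebra $\g h'$ is the sum of its
$A$-weight spaces. If it contains a non-zero $Y\in\g g_{-\alpha}$ with $\alpha>0$, it
contains $(\ad Y)^2\g g_\alpha$, which equals $\g g_{-\alpha}$ by $\g{sl}_2$-theory.
Hence $\g h'+\g m$ is a parabolic subalgebra $\g q$, and
$\g h'\supset\g s+\g a+\g n_Q$. The kernel of the Killing form on $\g h'$ is $\g n_Q$.
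Thus $H'$ normalizes $\g n_Q$, that is, $H'\subset Q$.

b) This is the Borel density theorem, Fact \ref{factlie}.a.

c) If $Q=G$, then $\g h$ is an ideal of $\g g$.
\end{proof}

Let $H$ be full in $Q$. We set
\[\textstyle J:=\{i\in I\mid \g s_i\not\subset\g h\},\qquad
\g s':=\bigoplus_{i\in J}\g s_i,\qquad S'':=\prod_{i\notin J}S_i\subset H .\]
Let $\rho:Q\to\Aut(\g s')$ be the natural morphism and $R$ its kernel. The Cartan
decomposition of $L$ gives
\begin{equation}\label{eqR}
R=S''\,(K\cap R)\,A_QN_Q .
\end{equation}

\begin{lem}\label{lemdisc}
If $H$ is full in $Q$, the group $\Lambda:=\rho(H)$ is discrete, and
$\g h\subset\g s''\oplus\g z\oplus\g n_Q$.
\end{lem}

\begin{proof}
Let $H_1$ be the closure of $HA_QN_Q$. The algebras $\g h$ and $\g h_1$ are normalized
by $H$, hence by $SA_Q$. So each of them is the sum of some of the $\g s_i$ and of its
intersections with $\g z$ and $\g n_Q$. This gives the second claim.

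Consider the normalizer of $\g h$ in $Q$, modulo $H^0$. In this Lie group the image of
$H$ is discrete, and the closure of the image of $A_QN_Q$ is connected, solvable and
normal. By Auslander's theorem (Fact \ref{factlie}.b), $\g h_1/\g h$ is solvable.
Therefore $\g h_1$ contains no $\g s_i$ with $i\in J$. By \eqref{eqR}, $H_1$ contains
a cocompact subgroup of $R$, so $\rho(H_1)$ is closed. Its Lie algebra is zero.
\end{proof}

\subsection{Subgroups of Finite Covolume}

\begin{lem}\label{lemNQ}
Let $H$ be full in $Q$. Assume that the closure $H_2$ of $HN_Q$ has finite covolume
in $Q$. Then $H$ contains $N_Q$, the group $\Lambda$ is a lattice in $\rho(Q)$, and
the map $Q/H\to\rho(Q)/\Lambda$ is proper.
\end{lem}

\begin{proof}
By Lemma \ref{lemdisc}, the group $HR$ is closed and $R$ is open in it. So
$H_2\subset HR$, and $H_2\cap R$ is the closure of $(H\cap R)N_Q$. By
Fact \ref{factlie}.c, both $Q/HR=\rho(Q)/\Lambda$ and $HR/H_2=R/(H_2\cap R)$ have
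finite invariant measures. Consequently $\Lambda$ is a lattice, and the image of
$H\cap R$ under the projection $Q\to A_Q$ has cocompact closure.

This image thus contains an element $a$ which contracts $\g n_Q$. By \eqref{eqR}, and
since $S''\subset H$, the group $H$ contains an element $h=\tau ca$ with $\tau\in N_Q$
and $c\in K\cap L$. Conjugation by $ca$ is a contracting automorphism $\phi$ of $N_Q$.
The convergent product $u=\tau\phi(\tau)\phi^2(\tau)\cdots$ satisfies $u^{-1}hu=ca$.
Replacing $H$ by $u^{-1}Hu$, we may assume that $h=ca$.

Let $g=l\tau'\in H$, with $l\in L$ and $\tau'\in N_Q$. Along a sequence $n\to\infty$
such that $c^n\to e$, we have $h^ngh^{-n}=c^nlc^{-n}\phi^n(\tau')\to l$. Hence
$H=(H\cap L)(H\cap N_Q)$. As $H$ is full, $H\cap N_Q$ is Zariski dense in $N_Q$. This
group is connected, because $\phi$ induces an automorphism of it whose iterates send
any given element into the identity component. Closed connected subgroups of $N_Q$ are
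algebraic, so $N_Q\subset H$.

Finally $H\cap R$ contains $S''N_Q$ and its image in $A_Q$ has cocompact closure. By
\eqref{eqR} it is cocompact in $R$, which gives the last claim.
\end{proof}

%3
\section{Uniform Recurrence}\label{chrec}
\bq
We describe the walk in Iwasawa coordinates, and use this description to prove
recurrence when $H$ has finite covolume in $Q$.
\eq

\subsection{Iwasawa Coordinates}

For $k\in K$ we write
\begin{equation}\label{eqiwa}
g_n\cdots g_1k=k_n\,e^{s_n}\,\tau_n,\qquad k_n\in K,\; s_n\in\g a,\;\tau_n\in N .
\end{equation}
Thus $s_n=\sigma(g_n\cdots g_1,kP)$, where $\sigma$ is the Iwasawa cocycle. We denote
by $\lambda\in\g a$ the Lyapunov vector (Fact \ref{factlim}), and by $d$ a right
invariant Riemannian distance on $N$.

\begin{lem}\label{lemtau}
There are $c,C>0$ such that, for all $k\in K$ and $\ell\geq1$,
\[\PP\big(d(\tau_n,\tau_\ell)\leq Ce^{-c\ell}\text{ for all }n\geq\ell\big)
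\geq1-Ce^{-c\ell}.\]
The law of $\tau_\infty:=\lim\tau_n$ depends continuously on $k$ and gives no mass to
proper algebraic subsets of $N$.
\end{lem}

\begin{proof}
Decomposing $g_{n+1}k_n$, we find $\tau_{n+1}\tau_n^{-1}=e^{-s_n}\tau'e^{s_n}$, where
$\tau'$ lies in a fixed compact subset of $N$. By Fact \ref{factlim}.a, outside an
event of probability exponentially small in $\ell$, we have
$\alpha(s_n)\geq n\alpha(\lambda)/2$ for all $\alpha\in\Pi$ and $n\geq\ell$. Summing a
geometric series gives the inequality. Each $\tau_\ell$ is continuous in $k$ and the
estimate is uniform, whence the continuity.

Let $P^-=\vartheta(P)$ and let $\check\nu$ be the stationary measure on $G/P^-$ of the
law of $g_1^{-1}$. By Fact \ref{factflag}, every translate of $\check\nu$ gives full
mass to the open cell $NP^-/P^-$. On this cell, $e^{-s_n}$ converges locally uniformly
to the base point. Since $K$ is compact, we get almost surely
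\[g_1^{-1}\cdots g_n^{-1}\check\nu=k\tau_n^{-1}e^{-s_n}k_n^{-1}\check\nu
\longrightarrow\delta_{k\tau_\infty^{-1}P^-}.\]
Taking expectations shows that $k\tau_\infty^{-1}P^-$ has law $\check\nu$. We conclude
by Fact \ref{factflag}.
\end{proof}

Let $E$ be a finite-dimensional algebraic representation of $P$, with an $M$-invariant
norm. The space $E^N$ of $N$-fixed vectors is $A$-stable. Let $\pr$ be the
$A$-equivariant projection of $E$ onto the sum of the weight spaces which meet $E^N$
non-trivially.

\begin{df}
The module $E$ is \emph{expanding} if every weight $\chi$ of $A$ in $E^N$ satisfies
$\chi(\lambda)>0$.
\end{df}

\begin{lem}\label{lemexp}
a) For every $\eps>0$ there is $r>0$ such that, for all $k\in K$ and all unit vectors
$w\in E$,
\[\PP\big(\|\tau_\infty\|_{{\rm End}(E)}\leq r^{-1}\text{ and }
\|\pr(\tau_\infty w)\|\geq r\big)\geq1-\eps .\]
b) If $E$ is expanding, there is $c>0$ such that
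$\PP(\|e^{s_n}\tau_nw\|\geq e^{cn})\to1$, uniformly in $k$ and in the unit vector $w$.
\end{lem}

\begin{proof}
a) By Engel's theorem the span of $Nw$ contains a non-zero $N$-fixed vector. So the
polynomial map $\tau\mapsto\pr(\tau w)$ is not zero, and by Lemma \ref{lemtau} it
almost surely does not vanish at $\tau_\infty$. The laws of the pairs
$(\|\tau_\infty\|,\|\pr(\tau_\infty w)\|)$ depend continuously on $(k,w)$. They form a
compact, hence tight, family of probability measures on $]0,\infty[^2$.

b) Combine a), Lemma \ref{lemtau} and Fact \ref{factlim}.a.
\end{proof}

\subsection{A Contracted Function}

\begin{prop}\label{proprec}
Assume that $H$ has finite covolume in $Q$. Then the walk on $X=G/H$ is uniformly
recurrent in law and, for every $x$, the empirical measures of almost every trajectory
form a tight family.
\end{prop}

\begin{proof}
Lemmas \ref{lemfull}.b and \ref{lemNQ} apply. If $J$ is empty, $X$ is compact, so we
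assume it is not. For $q\in Q$, let $\Delta(q)$ be the set of non-zero nilpotent
$w\in\g s'$ such that $e^{\ad w}\in\rho(q)\Lambda\rho(q)^{-1}$. We have
$\Delta(q'q)=\rho(q')\Delta(q)$, and $K\cap Q$ acts isometrically on $\g s'$. Hence
for $\delta>0$ the formula
\[u_\delta(kqH):=\sup\{\|w\|^{-\delta}\mid w\in\Delta(q)\}\qquad(k\in K,\ q\in Q),\]
with $\sup\emptyset=0$, defines a locally bounded Borel function on $X$. It is proper
by Fact \ref{factlie}.e and Lemma \ref{lemNQ}.

By Fact \ref{factlie}.d, there is $\eps_0>0$ such that, for every $q$, the elements of
$\Delta(q)$ of norm at most $\eps_0$ lie in a conjugate of $\g n':=\g n\cap\g s'$ under
$K\cap S$. Given $x\in X$, we can therefore choose the expression $x=kqH$ so that these
elements lie in $\g n'$ itself. With the notation \eqref{eqiwa} we have
$g_n\cdots g_1x=k_ne^{s_n}\tau_nqH$, and so
\[u_\delta(g_n\cdots g_1x)\leq e^{\delta Z_n}u_\delta(x)+(e^{c_0n}/\eps_0)^\delta,
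\qquad Z_n:=\log\big\|\rho(e^{s_n}\tau_n)^{-1}|_{\g n'}\big\| .\]
We always have $|Z_n|\leq c_0n$. The weights of $\g n'$ are positive roots. So, by
Lemma \ref{lemtau} and Fact \ref{factlim}.a, there is $c>0$ such that $Z_n\leq-cn$ with
probability tending to $1$, uniformly in $k$. Fix $n$ such that $\EE Z_n\leq-1$ for all
$k$. For $\delta$ small enough,
\[\EE e^{\delta Z_n}\leq1-\delta+\delta^2(c_0n)^2<1 .\]
The function $u_\delta$ thus satisfies the hypothesis of Fact \ref{factuch}.
\end{proof}

%4
\section{The Limit Measures Have No Atoms}\label{chatom}
\bq
In Chapters \ref{chatom} and \ref{chdrift}, $Q\neq G$ is a parabolic subgroup
containing $P$, the group $H$ is full in $Q$ and contains $N_Q$, and $\nu$ is a
stationary probability measure on $X=G/H$. We do not assume that $\Lambda$ is a lattice.
\eq

\subsection{The Limit Measures in the Fiber}\label{secfib}

Let $B$ be the space of sequences $b=(b_1,b_2,\ldots)$ in the support of $\mu$, with
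the product measure $\beta$ and the shift $T$. Let $\nu_b$ be the limit measures of
$\nu$ and $\xi:B\to G/P$ the boundary map (Facts \ref{factnub} and \ref{factflag}).
Choose a Borel map $k:B\to K$ with $\xi(b)=k(b)P$. Almost surely,
\[p_n(b):=k(b)^{-1}b_1\cdots b_n\,k(T^nb)\]
belongs to $P$. Let $z_n(b)\in Me^{\sigma_n(b)}$ be its component in $MA$. The vector
$\sigma_n(b)=\sigma(b_1\cdots b_n,\xi(T^nb))$ is a Birkhoff sum, and
$\sigma_n(b)/n\to\lambda$ almost surely. Conditionally on $T^nb$, we have
\begin{equation}\label{eqpn}
p_n(b)\in Me^{s_n}\tau_n\quad\text{and}\quad\sigma_n(b)=s_n,
\end{equation}
where \eqref{eqiwa} is applied to $k=k(T^nb)$ and $g_j=b_{n+1-j}$.

The image of $\nu_b$ in $G/Q$ is the Dirac mass at $k(b)Q$. Hence
$m_b:=k(b)^{-1}\nu_b$ is a probability measure on the fiber $F:=Q/H$, and
\[m_b=p_n(b)\,m_{T^nb}.\]
On $\Omega:=B\times F$ consider the measure
$\beta^F:=\int\delta_b\otimes m_b\,d\beta(b)$ and the map
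$\hT(b,y):=(Tb,p_1(b)^{-1}y)$. The last equation shows that, for $\omega=(b,y)$ of law
$\beta^F$,
\begin{equation}\label{eqindep}
\hT^n\omega\text{ has law }\beta^F\text{ and is independent of }(b_1,\ldots,b_n).
\end{equation}

From now until the end of Chapter \ref{chdrift} we assume that $J\neq\emptyset$. For
$i\in J$ let $\theta_i$ be the highest root of $\g s_i$ and $\g u_i$ its root space, so
that $\g u_i=\g s_i^N$. The algebra $\g u:=\bigoplus_{i\in J}\g u_i$ is abelian. By
Lemma \ref{lemdisc}, $U:=\exp\g u$ acts on $F$ with discrete stabilizers. The element
$p_n(b)$ acts on $\g u_i$ as $z_n(b)$ does, by a similarity of ratio
$e^{\theta_i(\sigma_n(b))}$.

\subsection{Expansion of the Tangent Bundle}
\bq
We remove from $X$ the directions which do not interact with $\g s'$, and show that
all the remaining ones are expanded.
\eq

Let $\Theta'$ be the union of the $\Theta_i$ for $i\in J$, let $\Theta''$ be the set of
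simple roots orthogonal to $\Theta'$, and let $Q^*:=Q_{\Theta'\cup\Theta''}\supset Q$.
The Dynkin diagram of $G$ is connected and $\emptyset\neq\Theta'\neq\Pi$, so
$Q^*\neq G$. The algebra $\g s'$ is still an ideal in the Levi subalgebra of $\g q^*$,
and $\rho$ extends to $Q^*$ with the same image. Let $H^*\subset Q^*$ be the inverse
image of $\Lambda$. Its Lie algebra $\g h^*$ is the kernel of $\g q^*\to\g s'$. Let
\[\pi:X\longrightarrow X^*:=G/H^*\]
be the projection. It sends $F$ onto $\rho(Q)/\Lambda$. The $P$-module
$E:=\g g/\g h^*$ is an extension
\[0\longrightarrow\g s'\longrightarrow E\longrightarrow\g g/\g q^*\longrightarrow0 .\]

\begin{lem}\label{lemsplit}
We have $E^N=\g u$. In particular $E$ is expanding.
\end{lem}

\begin{proof}
The space $E^N$ is spanned by weight vectors, and $\g s'$ has no weight in common with
$\g g/\g q^*$. So it is enough to exclude a non-zero $Y\in\g g_{-\gamma}$ with
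$[\g n,Y]\subset\g h^*$, where $\gamma$ is a positive root not spanned by
$\Theta'\cup\Theta''$.

The bracket $[\vartheta Y,Y]$ is a non-zero multiple of the coroot of $\gamma$. Since
it lies in $\g h^*$, the root $\gamma$ is orthogonal to $\Theta'$. As
$\langle\gamma,\gamma\rangle>0$, some simple root $\alpha$ occurring in $\gamma$
satisfies $\langle\alpha,\gamma\rangle>0$. By $\g{sl}_2$-theory, $[\g g_\alpha,Y]$ is
not zero, and it lies in $\g h^*\cap\g g_{\alpha-\gamma}$. The only negative roots
occurring in $\g h^*$ are spanned by $\Theta''$. Hence $\gamma-\alpha$ is in the span
of $\Theta''$. It follows that $\alpha$ is orthogonal to $\Theta'$, that is,
$\alpha\in\Theta''$. Then $\gamma$ is spanned by $\Theta''$, a contradiction.
\end{proof}

The tangent space of $X^*$ at $x=kqH^*$, where $k\in K$ and $q\in Q^*$, is
$\g g/\Ad(k)\g h^*$. The quotient norms define a Riemannian metric on $X^*$, for which
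each $g\in G$ is $\|\Ad g\|$-Lipschitz. We identify this tangent space isometrically
with $E$ by means of $\Ad(k)$. The differential of $g_n\cdots g_1$ at $x$ then becomes
$e^{s_n}\tau_n$. By Lemmas \ref{lemsplit} and \ref{lemexp}.b and the Lipschitz bound,
there is $n_0$ such that every unit tangent vector $w$ of $X^*$ satisfies
\begin{equation}\label{equnif}
\textstyle\int_G\log\|dg(w)\|\,d\mu^{*n_0}(g)\geq1 .
\end{equation}

\subsection{Using the Joining Measure}

\begin{prop}\label{propatom}
For almost every $b$, the measure $\pi_*m_b$ has no atoms.
\end{prop}

\begin{proof}
Let $\nu^*=\pi_*\nu$. We must prove that the joining measure
$\nu^*\boxtimes\nu^*=\int\nu^*_b\otimes\nu^*_b\,d\beta(b)$ gives no mass to the
diagonal. Let $(x_j,y_j)$ be the walk on $X^*\times X^*$ with step law $\mu^{*n_0}$,
acting diagonally, and initial law $\nu^*\otimes\nu^*$. Each $x_j$ has law $\nu^*$, and
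the law of $(x_j,y_j)$ converges to $\nu^*\boxtimes\nu^*$.

The measure $\nu^*$ has no atoms, because its image in $G/Q^*$ has none. So
$f_j:=-\log d(x_j,y_j)$ is almost surely finite. Moreover
$|f_{j+1}-f_j|\leq c_1:=c_0n_0$.

Fix $\eps>0$ and a compact set $D$ with $\nu^*(D)\geq1-\eps$. By \eqref{equnif} and
uniform differentiability on compact sets, there is $t_0$ such that
\[\EE(f_{j+1}-f_j\mid x_j,y_j)\leq-\tfrac12
\qquad\text{whenever }x_j\in D\text{ and }f_j\geq t_0 .\]
Choose $t_1>t_0$ and a $C^2$ function $\psi$ which vanishes on $]-\infty,t_0]$, with
$0\leq\psi''\leq\eps$ everywhere and $\psi'=1$ on $[t_1,\infty[$. Taylor's formula gives
\begin{align*}
\EE\big(\psi(f_{j+1})-\psi(f_j)\big)
&\leq-\tfrac12\PP(f_j>t_1,\ x_j\in D)+c_1\PP(x_j\notin D)+\eps c_1^2\\
&\leq-\tfrac12\PP(f_j>t_1)+\eps(1+c_1+c_1^2).
\end{align*}
On the other hand, dominated convergence gives
\[\tfrac1n\EE\big(\psi(f_n)-\psi(f_0)\big)\geq-\EE\min(c_1,\psi(f_0)/n)
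\longrightarrow0 .\]
Averaging over $j$, we find $\liminf_j\PP(f_j>t_1)\leq2\eps(1+c_1+c_1^2)$. This bounds
the $\nu^*\boxtimes\nu^*$-measure of the open neighborhood $\{d<e^{-t_1}\}$ of the
diagonal. As $\eps$ is arbitrary, the diagonal is null.
\end{proof}

\begin{cor}\label{corU}
For almost every $b$, every $U$-orbit is null for $\pi_*m_b$.
\end{cor}

\begin{proof}
For $r>0$ let $\varphi_r(b,y)$ be the $\pi_*m_b$-measure of
$\{e^u\pi(y)\mid u\in\g u,\ \|u\|\leq r\}$. For fixed $r$ and $r'$, and almost every
$\omega$, we have $\varphi_r(\omega)\leq\varphi_{r'}(\hT^n\omega)$ for $n$ large,
because $z_n(b)^{-1}$ tends to $0$ on $\g u$. Since $\hT$ preserves $\beta^F$, Fatou's
lemma gives $\int\varphi_r\,d\beta^F\leq\int\varphi_{r'}\,d\beta^F$. By
Proposition \ref{propatom}, the right-hand side tends to $0$ with $r'$.
\end{proof}

%5
\section{Invariance of the Limit Measures}\label{chdrift}
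\bq
We prove here that the measures $m_b$ are invariant under one of the groups $S_i$ with
$i\in J$ (Proposition \ref{propsimple}).
\eq

\subsection{The Conditioned Walk}
\bq
We resample the first $n$ letters of $b$, keeping $\sigma_n$ fixed up to a bounded
error. The next lemma is a form of the law of the angles of \cite{BQ2}.
\eq

Let $\cO$ be the open unit ball of $\g a$. For $b\in B$, $t\in\cO$ and a word
$a=(a_1,\ldots,a_n)$, we set
\[b^a:=(a_1,\ldots,a_n,b_{n+1},b_{n+2},\ldots),\qquad
t^a:=t+\sigma_n(b^a)-\sigma_n(b).\]
Let $\beta_{n,b,t}$ be the measure $\mu^{\otimes n}$ conditioned on the event
$\{t^a\in\cO\}$. For $w=\sum_{i\in J}w_i$ in $\g s'$, we put
\[|w|_{n,b}:=\max_{i\in J}e^{\theta_i(\sigma_n(b))}\|w_i\| .\]

\begin{lem}\label{lemangle}
There is $r>0$ with the following property. For almost every $b$, all $t\in\cO$ and all
$\eta>0$, if $n$ is large enough then, for every $w\in\g s'$, the inequalities
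\[r\,|w|_{n,b}\leq\|p_n(b^a)w\|\leq r^{-1}|w|_{n,b},\qquad
d(p_n(b^a)w,\g u)\leq\eta\,|w|_{n,b}\]
hold with $\beta_{n,b,t}$-probability at least $3/4$.
\end{lem}

\begin{proof}
Let $\ell=\lceil(\log n)^2\rceil$, so that $e^{-c\ell}$ decays faster than any power of
$n$. We first check that almost surely, for $n$ large,
\begin{equation}\label{eqlil}
\|\sigma_n(b)-n\lambda\|\leq\sqrt{n\log n}.
\end{equation}
Use \eqref{eqpn}, Lemma \ref{lemtau} and Fact \ref{factlim}.a. Outside events whose
probabilities are summable in $n$, the vector $s_n$ is in the Weyl chamber and
$\tau_n\tau_\ell^{-1}$ is bounded. The Cartan projection $\kappa(\tau_\ell)$ is always
$O(\ell)$. Hence $\kappa(b_1\cdots b_n)=\kappa(e^{s_n}\tau_n)=\sigma_n(b)+O(\ell)$, and
\eqref{eqlil} follows from Fact \ref{factlim}.b.

Fix such a $b$, and apply \eqref{eqiwa} to $k=k(T^nb)$ and $g_j=a_{n+1-j}$. The
conditioning event is
\[\mathcal E=\{s_n\in n\lambda+v+\cO\},\qquad v:=\sigma_n(b)-t-n\lambda .\]
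By \eqref{eqlil} and Fact \ref{factlim}.d, $\PP(\mathcal E)$ is bounded below by a
fixed negative power of $n$. The probability of $\mathcal E$ given $g_1,\ldots,g_\ell$
is also computed by Fact \ref{factlim}.d, with $n-\ell$ in place of $n$ and a vector
$v'=v+O(\ell)$ in place of $v$. Since $q(v')/(n-\ell)-q(v)/n\to0$, we obtain, uniformly,
\[\PP(\mathcal E\mid g_1,\ldots,g_\ell)/\PP(\mathcal E)\longrightarrow1 .\]
So conditioning multiplies the law of $\tau_\ell$ by a density tending uniformly to
$1$. Moreover, by Lemma \ref{lemtau},
\[\PP\big(d(\tau_n,\tau_\ell)>Ce^{-c\ell}\mid\mathcal E\big)
\leq Ce^{-c\ell}/\PP(\mathcal E)\longrightarrow0 .\]
Lemma \ref{lemexp}.a, applied to the modules $\g s_i$, therefore passes from
$\tau_\infty$ to $\tau_n$ and to the conditioned measure. It gives a constant $r_0>0$
such that, for $n$ large, with $\beta_{n,b,t}$-probability at least $3/4$,
\[\|\tau_nw_i\|\leq r_0^{-1}\|w_i\|\quad\text{and}\quad
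\|\pr(\tau_nw_i)\|\geq r_0\|w_i\|\qquad\text{for all }i\in J .\]
Here $\pr$ is the projection onto $\g u_i$. Now $p_n(b^a)\in Me^{s_n}\tau_n$. On
$\mathcal E$ we have $\|s_n-\sigma_n(b)\|\leq2$, so that
$(\theta_i-\gamma)(s_n)\to\infty$ for every weight $\gamma\neq\theta_i$ of $\g s_i$.
The inequalities follow.
\end{proof}

\subsection{The Exponential Drift}

For $\omega=(b,y)\in\Omega$, let $\Phi(\omega)$ be the leafwise measure of $m_b$ at $y$
along $U$ (Fact \ref{factleaf}). It is a Radon measure on $\g u$, defined up to a
scalar, whose support contains $0$. To give the space of such classes a topology, we
normalize them against a fixed non-negative function of $C_c(\g u)$ which is positive
at $0$. By uniqueness of leafwise measures we have, almost surely and for all $n$,
\begin{equation}\label{eqphi}
\Phi(\omega)=z_n(b)_*\Phi(\hT^n\omega).
\end{equation}

\begin{prop}\label{propdrift}
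For almost every $\omega$, the closed group of translations of $\g u$ which preserve
$\Phi(\omega)$ up to a scalar is not discrete.
\end{prop}

\begin{proof}
{\bf First step: a good set.} Endow $W:=\Omega\times\cO$ with the product of $\beta^F$
and the normalized Lebesgue measure. The $\sigma$-algebras $\mathcal Q_n$ generated by
the maps $(b,y,t)\mapsto(\hT^n(b,y),t-\sigma_n(b))$ decrease with $n$. For $c=(b,y,t)$
and a word $a$ of length $n$, let
\[c^a:=(b^a,\ p_n(b^a)p_n(b)^{-1}y,\ t^a).\]
These points make up the atom of $c$ for $\mathcal Q_n$. By \eqref{eqindep} and the
translation invariance of Lebesgue measure,
\[\textstyle\EE(\varphi\mid\mathcal Q_n)(c)=\int\varphi(c^a)\,d\beta_{n,b,t}(a)\]
for bounded Borel $\varphi$ and almost every $c$.

Fix $\eps>0$. By Lusin's theorem there is a compact set $\cK\subset W$ of measure at
least $1-\eps$ on which $\Phi$ is continuous and on which \eqref{eqphi} and
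Fact \ref{factleaf}.a hold. Let $\cK'$ be the set of $c\in\cK$ such that
$\beta_{n,b,t}(\{a\mid c^a\in\cK\})\geq3/4$ for all $n$. By Doob's maximal inequality,
$\cK'$ has measure at least $1-5\eps$. It suffices to prove the claim for almost every
$c=(b,y,t)\in\cK'$.

\medskip\noindent
{\bf Second step: nearby points.} For almost every such $c$, the point $y$ is in the
support of the restriction of $m_b$ to $\{y'\mid(b,y',t)\in\cK'\}$. By
Corollary \ref{corU}, there are points $c_j=(b,y_j,t)\in\cK'$ with $y_j\to y$ and
$\pi(y_j)\notin U\pi(y)$. Since $S''N_Q$ acts trivially on $F$, we can write
\[y_j=\exp(v_j+v'_j)\,y,\qquad v_j\in\g s'\smallsetminus\g u,\quad v'_j\in\g z,\quad
v_j\to0,\quad v'_j\to0 .\]

For $v\in\g s'\smallsetminus\g u$, let $D_n(v):=|p_n(b)^{-1}v|_{n,b}$. The ratios
$D_{n+1}(v)/D_n(v)$ are bounded by a constant $C_1$ depending only on $\mu$. We claim
that $D_n(v)\to\infty$. Choose $i$ with $v_i\notin\g u_i$ and, among the non-zero weight
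components $v_\gamma$ of $v_i$, one for which $\gamma(\lambda)$ is minimal. Then
$\gamma\neq\theta_i$. As $\g n$ raises the weights, the $\gamma$-component of
$p_n(b)^{-1}v_i$ is $z_n(b)^{-1}v_\gamma$. Therefore
$D_n(v)\geq e^{(\theta_i-\gamma)(\sigma_n(b))}\|v_\gamma\|\to\infty$.

Fix $\eps_1>0$ and let $n_j$ be the first $n$ such that $D_n(v_j)\geq\eps_1$. Then
$n_j\to\infty$ and, for $j$ large, $D_{n_j}(v_j)\leq C_1\eps_1$.

\medskip\noindent
{\bf Third step: the drift.} Three events of probability at least $3/4$ have a common
point. So for $j$ large there is a word $a^j$ of length $n_j$ such that $c^{a^j}$ and
$c_j^{a^j}$ both belong to $\cK$, and such that the inequalities of
Lemma \ref{lemangle} hold for $w=p_{n_j}(b)^{-1}v_j$, with constants $\eta_j\to0$.

These two points have the same coordinates in $B$ and in $\cO$. Their coordinates in
$F$ differ by $\exp(q_jv_j+q_jv'_j)$, where $q_j:=p_{n_j}(b^{a^j})p_{n_j}(b)^{-1}$. We
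have $\|q_jv'_j\|=\|v'_j\|\to0$. The component $\zeta_j$ of $q_j$ in $MA$ stays in
$M\exp(2\cO)$. After extraction,
\[\zeta_j\to\zeta,\qquad q_jv_j\to u\in\g u,\qquad c^{a^j}\to(b',y',t')\in\cK,\qquad
c_j^{a^j}\to(b',e^uy',t')\in\cK,\]
with $r\eps_1\leq\|u\|\leq r^{-1}C_1\eps_1$. By \eqref{eqphi}, the values of $\Phi$ at
$c^{a^j}$ and $c_j^{a^j}$ are $\zeta_{j*}\Phi(b,y)$ and $\zeta_{j*}\Phi(b,y_j)$. The
continuity of $\Phi$ on $\cK$ gives
\[\Phi(b',y')=\zeta_*\Phi(b,y)=\Phi(b',e^uy').\]
By Fact \ref{factleaf}.a, translation by $u$ preserves $\Phi(b',y')$ up to a scalar.
Thus translation by $\zeta^{-1}u$ preserves $\Phi(b,y)$ up to a scalar. This vector is
non-zero, of norm $O(\eps_1)$, and $\eps_1$ is arbitrary.
\end{proof}

Let $V(\omega)\neq0$ be the identity component of this group of translations. It is a
subspace of $\g u$, and $V(\omega)=z_n(b)V(\hT^n\omega)$.

\begin{cor}\label{corinv}
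Almost surely, $\Phi(\omega)$ is invariant under $V(\omega)$.
\end{cor}

\begin{proof}
Translation by $u\in V(\omega)$ multiplies $\Phi(\omega)$ by $e^{\chi_\omega(u)}$, where
$\chi_\omega$ is a linear form. By \eqref{eqphi},
$\chi_{\hT^n\omega}=\chi_\omega\circ z_n(b)$. If $\chi_\omega\neq0$, then
$\|\chi_{\hT^n\omega}\|\to\infty$. By Poincar\'e recurrence, $\chi_\omega=0$ almost
surely.
\end{proof}

\subsection{Using Ratner's Theorem}

\begin{prop}\label{propsimple}
If $\nu$ is ergodic, there is $i\in J$ such that $m_b$ is $S_i$-invariant for almost
every $b$.
\end{prop}

\begin{proof}
Disintegrate $m_b$ along the map $y\mapsto V(b,y)$. By Corollary \ref{corinv} and
Fact \ref{factleaf}.b, each piece is invariant under the corresponding group $\exp V$.
Decompose it further into ergodic components. We obtain $\exp V(\omega)$-invariant and
ergodic probability measures $m_\omega$ on $F$ such that
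\[\textstyle m_b=\int_Fm_{(b,y)}\,dm_b(y)\qquad\text{and}\qquad
m_\omega=p_n(b)\,m_{\hT^n\omega}.\]
The second equality comes from the uniqueness of both decompositions.

Write $F=L/\bar H$ with $\bar H=H/N_Q$, and let $L_1$ be the normalizer of $\bar H^0$
in $L$. The normal subgroup $S$ of $L$ lies in $L_1$, so it preserves each fiber of
$F\to L/L_1$. By ergodicity, $m_\omega$ lives on a single fiber. Such a fiber is the
quotient of a conjugate of the Lie group $L_1/\bar H^0$ by a discrete subgroup. By
Ratner's theorem (Fact \ref{factrat}), $m_\omega$ is carried by a single orbit of the
identity component $L_\omega$ of its stabilizer in $L$.

Let $\g d(\omega)\subset\g s'$ be the projection of $\g l_\omega$. It contains
$V(\omega)$. The probability measure $\pi_*m_\omega$ is invariant under the connected
Lie group $\rho(L_\omega)$ and is carried by one orbit, with discrete stabilizers. This
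group is therefore unimodular, and $\pi_*m_\omega$ is induced by a well-defined Haar
measure on it. Let $e(\omega)\in\bigwedge\g s'$ be the exterior product of a basis of
$\g d(\omega)$ of volume $1$ for this Haar measure. It is defined up to sign, and
\begin{equation}\label{eqe}
e(\omega)=\pm\,p_n(b)\,e(\hT^n\omega).
\end{equation}

Write $\bigwedge\g s'=E_0\oplus E_1$, where $E_0$ is the space of $S$-fixed vectors and
$E_1$ the sum of the non-trivial irreducible $S$-submodules. The weights of $E_1^N$ are
non-zero dominant weights of $\g s'$, hence non-zero combinations of $\Theta'$ with
non-negative coefficients. So $E_1$ is an expanding $P$-module. Let $e_1(\omega)$ be the
component of $e(\omega)$ in $E_1$. By \eqref{eqpn}, \eqref{eqindep}, \eqref{eqe} and
Lemma \ref{lemexp}.b,
\[\beta^F\big(\|e_1(\omega)\|\geq e^{cn}\|e_1(\hT^n\omega)\|\big)\longrightarrow1 .\]
These two norms have the same law, so $e_1=0$ almost surely. Thus $\g d(\omega)$ is a
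non-zero ideal of $\g s'$, and it contains some $\g s_i$.

The algebra $\g l_\omega$ contains $\g s''$. By Levi's theorem it also contains the
graph of a morphism from $\g s_i$ to $\g z$. Such a morphism is zero, since $\g z$ has
no non-compact simple subalgebra. Hence $m_\omega$ is $S_i$-invariant. The set of
indices $i\in J$ with this property is a $\hT$-invariant function of $\omega$. By
Fact \ref{factnub} it is almost surely constant.
\end{proof}

%6
\section{Classification of the Stationary Measures}\label{chend}
\bq
We finish the proof of Theorem \ref{thmmain}. It rests on the following statement, in
which $J$ may be empty.
\eq

\begin{prop}\label{propmain}
Let $H$ be full in $Q\neq G$ and contain $N_Q$. For every stationary probability
measure $\nu$ on $G/H$, almost all the measures $m_b$ are $Q^0$-invariant.
\end{prop}

\subsection{The Isometric Case}

\begin{proof}[Proof of Proposition \ref{propmain} when $J=\emptyset$]
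Here $H\supset SN_Q$, and $Q$ acts on $F$ through $L/S$.

We first show that $F$ is compact, by a fluctuation argument as in
\cite[\S4.4]{BB}. The image of $H$ in $A_Q$ is closed. If $F$ is not compact, this image
is not cocompact, and some non-zero continuous morphism $\chi:Q\to\R$ vanishes on $H$.
It defines a function on $F$ and a non-zero linear form on $\g a$, and
\[\chi(\sigma_n(b))=\chi(y)-\chi(p_n(b)^{-1}y).\]
Under $\beta^F$, the laws of the two terms on the right do not depend on $n$. So the
variables $\chi(\sigma_n(b))$ are tight, contrary to Fact \ref{factlim}.c.

The adjoint group of $L/S$ is compact, so $F$ has a $Q$-invariant Riemannian metric. Let
$C$ be the closure of the image of $Q$ in the compact group of isometries of $F$. The
morphism $P\to C$ is trivial on $N$ and has dense image. The compact space
$Y:=G\times_PC$ maps equivariantly onto $X$ by $[g,c]\mapsto g\,c(eH)$. By the
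Markov--Kakutani theorem, $\nu$ lifts to a stationary probability measure
$\tilde\nu$ on $Y$.

The right action of $C$ on $Y$ commutes with $G$. By Fact \ref{factGR}, it permutes a
finite set of ergodic stationary measures, so $C^0$ fixes each of them. Hence
$\tilde\nu$ and its limit measures are right $C^0$-invariant. The measure
$k(b)^{-1}\tilde\nu_b$ lives on the fiber $C$. As $C^0$ is a compact normal subgroup,
this measure is also left $C^0$-invariant. Its image $m_b$ is therefore $Q^0$-invariant.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Proposition \ref{propmain}]
We argue by induction on $|J|$, and assume $J\neq\emptyset$. By ergodic decomposition
we may suppose that $\nu$ is ergodic. Let $i$ be given by Proposition \ref{propsimple}
and let $H_1$ be the closure of $S_iH$. It is a group, because $S_iN_Q$ is normal in
$Q$. It is full in $Q$ and its set $J$ is smaller. By induction, the image of $m_b$ in
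$Q/H_1$ is $Q^0$-invariant.

For $q\in Q^0$, the measures $m_b$ and $q\,m_b$ are thus $S_i$-invariant and have the
same image in $Q/H_1$. It remains to see that an $S_i$-invariant probability measure
$m$ on $F$ is determined by this image.

By Lemma \ref{lemdisc}, the Lie algebras of $\bar H=H/N_Q$ and $\bar H_1=H_1/N_Q$ are
sums of some $\g s_j$ and of a subalgebra of $\g z$, so these groups are unimodular.
Thus $m$ lifts to a right $\bar H$-invariant Radon measure on $L$. This lift is left
$S_i$-invariant. Since $S_i$ is closed and normal, and its Haar measure is preserved by
conjugation, the lift is also right $S_i$-invariant. It is therefore right
$\bar H_1$-invariant. This means that $m$ is the integral of the translates of the
invariant measure of $H_1/H$ against a Radon measure on $Q/H_1$. As $m$ is finite, the
invariant measure of $H_1/H$ is finite. Once it is normalized, the measure on $Q/H_1$
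is the image of $m$.
\end{proof}

\subsection{Existence, Uniqueness and Equidistribution}

\begin{proof}[Proof of Theorem \ref{thmmain}]
a) Suppose that $X$ carries a stationary probability measure. By Lemma \ref{lemfull},
we may assume that $H$ is full in some $Q\neq G$. Apply Proposition \ref{propmain} to
the closure $H_2$ of $HN_Q$. It gives a $Q^0$-invariant probability measure on $Q/H_2$.
Averaging over the finite group $Q/Q^0$, we see that $H_2$ has finite covolume in $Q$.
By Lemma \ref{lemNQ}, $H=H_2$. This proves the first claim. The second one follows,
since every weak cluster point of $\frac1n\sum_{j=1}^n\mu^{*j}*\delta_x$ is a finite
stationary measure.

b) We may assume that $Q\supset P$. By Lemmas \ref{lemfull} and \ref{lemNQ}, $H$ is
full in $Q\neq G$ and contains $N_Q$. Recurrence is Proposition \ref{proprec}. Let $\nu$
be a stationary probability measure. By Proposition \ref{propmain}, each $m_b$ is a
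combination of the $Q^0$-invariant probability measures on the components of $Q/H$.
Hence each $\nu_b=k(b)m_b$ is the natural lift of its image in $X_0$, and the same holds
for $\nu=\int\nu_b\,d\beta(b)$. Conversely, taking natural lifts commutes with the
action of $G$, so it preserves stationarity.

The compact space $X_0$ carries a stationary probability measure. All such measures
project onto the unique one on $G/Q$, and distinct ergodic ones are mutually singular.
So their number is at most the degree of the cover $X_0\to G/Q$, which is the number of
components of $Q/H$.

c) By b) there is only one stationary probability measure. By
Proposition \ref{proprec} and Fact \ref{factuch}, it is the only cluster point of the
two sequences.
\end{proof}

%A
\appendix
\section{Known Results}\label{app}
\bq
We state the results quoted in the text, for $G$ and $\mu$ as in the Introduction.
\eq

\subsection{Stationary Measures}

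\begin{fact}[Furstenberg; see {\cite[Chap.~2]{Book}}]\label{factnub}
Let $\nu$ be a stationary probability measure on a locally compact second countable
$G$-space $X$. For $\beta$-almost every $b$, the measures $b_1\cdots b_n\nu$ converge to
a probability measure $\nu_b$. One has $\nu_b=b_1\nu_{Tb}$ and
$\nu=\int\nu_b\,d\beta$. If $\nu$ is ergodic, the map $(b,x)\mapsto(Tb,b_1^{-1}x)$ is
ergodic for $\int\delta_b\otimes\nu_b\,d\beta$.
\end{fact}

\begin{fact}[{\cite[Chap.~10]{Book}}]\label{factflag}
Every flag variety of $G$ carries a unique stationary probability measure. It gives no
mass to proper Zariski closed subsets, and its limit measures are Dirac masses. On $G/P$
we write them $\delta_{\xi(b)}$.
\end{fact}

\begin{fact}[\cite{BQ4}]\label{factalg}
If $H'$ is an algebraic subgroup of $G$ and $G/H'$ carries a stationary probability
measure, then $G/H'$ is compact and $H'$ contains a conjugate of $AN$.
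\end{fact}

\begin{fact}[\cite{GR}]\label{factGR}
Let $C$ be a compact Lie group and $P\to C$ a continuous morphism, trivial on $N$, with
dense image. The isometric extension $G\times_PC$ of $G/P$ carries only finitely many
ergodic stationary probability measures.
\end{fact}

\begin{fact}[{\cite[\S3.1]{BB}, \cite[\S3]{BQ3}}]\label{factuch}
Let $u\geq0$ be a proper, locally bounded Borel function on $X$. Assume that
$\int u(gx)\,d\mu^{*n}(g)\leq a\,u(x)+a'$ for all $x$, with fixed $n\geq1$, $a<1$ and
$a'<\infty$. Then the walk is uniformly recurrent in law. For every $x$, the empirical
measures of almost every trajectory form a tight family, and their cluster points are
stationary.
\end{fact}

\subsection{Limit Laws}

\begin{fact}[{\cite[Chap.~10, 13 and 17]{Book}}]\label{factlim}
There is $\lambda\in\g a$, with $\alpha(\lambda)>0$ for all $\alpha\in\Pi$, such that
the following hold. Statements a), c) and d) are uniform in $\xi\in G/P$.\\
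a) For $\eps>0$, the $\mu^{*n}$-measure of
$\{g\mid\|\sigma(g,\xi)-n\lambda\|\geq\eps n\}$ decays exponentially.\\
b) Almost surely, $\|\kappa(b_1\cdots b_n)-n\lambda\|=O(\sqrt{n\log\log n})$, where
$\kappa$ is the Cartan projection. (For this order of the product, see
\cite[Cor.~A.4]{BB}.)\\
c) Under $\mu^{*n}$, the law of $(\sigma(g,\xi)-n\lambda)/\sqrt n$ converges to a
non-degenerate Gaussian law on $\g a$.\\
d) There are $c_2>0$ and a positive definite quadratic form $q$ on $\g a$ such that, for
every $r>0$, uniformly for $\|v\|\leq r\sqrt{n\log n}$,
\[\mu^{*n}(\{g\mid\sigma(g,\xi)\in n\lambda+v+\cO\})
=(c_2+o(1))\,n^{-\frac12\dim\g a}\,e^{-q(v)/n}.\]
\end{fact}

\subsection{Leafwise Measures and Unipotent Flows}

\begin{fact}[{\cite[\S4]{BQ1}}]\label{factleaf}
Let a vector group $\g u$ act, with discrete stabilizers, on a standard Borel space with
a probability measure $m$. The leafwise measures $\Phi(y)$ of $m$ along the orbits are
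Radon measures on $\g u$, with $0$ in their support, unique up to scalars and null
sets.\\
a) There is a conull set such that, if $y$ and $e^uy$ belong to it, then $\Phi(y)$ is
proportional to the translate of $\Phi(e^uy)$ by $u$.\\
b) Let $V_y$ be the identity component of the group of translations fixing $\Phi(y)$. In
the disintegration of $m$ along $y\mapsto V_y$, almost every piece is invariant under
the corresponding subspace.
\end{fact}

\begin{fact}[\cite{Rat}]\label{factrat}
On the quotient of a real Lie group by a discrete subgroup, a probability measure which
is invariant and ergodic under a connected $\Ad$-unipotent subgroup is carried by one
closed orbit of the identity component of its stabilizer.
\end{fact}

\subsection{Closed Subgroups of Lie Groups}

\begin{fact}[\cite{Fur} for a); {\cite[Chap.~I, VIII, XI]{Rag}} for the others]
\label{factlie}
\ \\
a) If $H$ has finite covolume in a real algebraic group, its Zariski closure contains
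all the unipotent and all the $\R$-diagonalizable one-parameter subgroups.\\
b) If $\Gamma$ is a discrete subgroup of a Lie group and $R_0$ a closed connected
solvable normal subgroup, the identity component of the closure of $\Gamma R_0$ is
solvable.\\
c) If $H_1\subset H_2\subset H_3$ are closed subgroups and $H_1$ has finite covolume in
$H_3$, then $H_1$ has finite covolume in $H_2$, and $H_2$ has finite covolume in
$H_3$.\\
d) (Zassenhaus) A Lie group has a neighborhood of $e$ whose intersection with any
discrete subgroup lies in a connected nilpotent subgroup. In a linear group, the
unipotent elements of this intersection thus lie in one unipotent subgroup.\\
e) (Kazhdan--Margulis) Let $\Lambda$ be a lattice in a semisimple linear group with
finitely many components and no compact factor. If $h_j\Lambda$ leaves every compact
set, there are unipotent elements $\gamma_j\neq e$ of $\Lambda$ with
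$h_j\gamma_jh_j^{-1}\to e$.
\end{fact}

{\small
\begin{thebibliography}{99}

\bibitem{AEV} A.~Avila, A.~Eskin and M.~Viana.
Continuity of the Lyapunov exponents of random matrix products. arXiv:2305.06009.

\bibitem{BdS} T.~B\'enard and N.~de Saxc\'e.
Random walks with bounded first moment on finite-volume spaces.
\emph{Geom. Funct. Anal.} 32, 2022.

\bibitem{BB} Y.~Benoist and C.~Bru\`ere.
Recurrence on affine Grassmannians. \emph{Ergodic Theory Dynam. Systems} 39, 2019.

\bibitem{BQ1} Y.~Benoist and J.-F.~Quint.
Mesures stationnaires et ferm\'es invariants des espaces homog\`enes.
\emph{Ann. of Math.} 174:1111--1162, 2011.

\bibitem{BQ2} Y.~Benoist and J.-F.~Quint.
Stationary measures and invariant subsets of homogeneous spaces (II).
\emph{J. Amer. Math. Soc.} 26, 2013.

\bibitem{BQ3} Y.~Benoist and J.-F.~Quint.
Stationary measures and invariant subsets of homogeneous spaces (III).
\emph{Ann. of Math.} 178, 2013.

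\bibitem{BQ4} Y.~Benoist and J.-F.~Quint.
Random walks on projective spaces. \emph{Compos. Math.} 150, 2014.

\bibitem{Book} Y.~Benoist and J.-F.~Quint.
\emph{Random Walks on Reductive Groups}. Springer, 2016.

\bibitem{EL} A.~Eskin and E.~Lindenstrauss.
Random walks on locally homogeneous spaces. Preprint.

\bibitem{EM} A.~Eskin and G.~Margulis.
Recurrence properties of random walks on finite volume homogeneous manifolds.
In \emph{Random Walks and Geometry}, 431--444. De Gruyter, 2004.

\bibitem{Fur} H.~Furstenberg.
A note on Borel's density theorem. \emph{Proc. Amer. Math. Soc.} 55, 1976.

\bibitem{GLM} T.~Gelander, A.~Levit and G.~Margulis.
Effective discreteness radius of stabilizers for stationary actions.
\emph{Michigan Math. J.} 72, 2022.

\bibitem{GLS} A.~Gorodnik, J.~Li and C.~Sert.
Stationary measures for $\SL_2(\R)$-actions on homogeneous bundles over flag varieties.
arXiv:2211.06911.

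\bibitem{GR} Y.~Guivarc'h and A.~Raugi.
Actions of large semigroups and random walks on isometric extensions of boundaries.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 40:209--249, 2007.

\bibitem{Rag} M.~S.~Raghunathan.
\emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Rat} M.~Ratner.
On Raghunathan's measure conjecture. \emph{Ann. of Math.} 134, 1991.

\bibitem{SS} O.~Sargent and U.~Shapira.
Dynamics on the space of $2$-lattices in $3$-space.
\emph{Geom. Funct. Anal.} 29, 2019. arXiv:1708.04464.

\bibitem{Wit} D.~Witte.
Cocompact subgroups of semisimple Lie groups. \emph{Contemp. Math.} 110, 1990.

\end{thebibliography}}

\end{document}
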